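\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\QQ}{\mathbf{Q}_G}
\newcommand{\be}{\mathbf{e}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\sg}{\mathsf{g}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fG}{\mathfrak{G}}
\newcommand{\ti}[1]{\widetilde{#1}}
\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\ed}{end}
\DeclareMathOperator{\dn}{down}
\DeclareMathOperator{\Ht}{height}
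\DeclareMathOperator{\sgn}{sgn}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\newtheorem{rema}[thm]{Remark}

\title[A general Borel presentation for quantum $K$-theory]{A general Borel presentation for the\\ quantum $K$-theory of flag manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give generators and relations for the (small) torus-equivariant quantum $K$-theory ring of every flag manifold $G/P$. The presentation is uniform in the Lie type and in the parabolic subgroup, holds over the integers, and requires no completion or localization. The $G$-equivariant ring turns out to be a polynomial ring, and the relations are given by the traces of an explicit Lax matrix; in non-simply-laced types, this matrix belongs to an outer component of a simply-laced group. We derive the presentation from relations in the equivariant $K$-group of the semi-infinite flag manifold. As applications, we obtain quantum Grothendieck polynomials in all types, a Vafa--Intriligator formula for the three-point $K$-theoretic Gromov--Witten invariants of $G/P$, and explicit difference Toda equations for the $J$-function of $G/B$ in all types.
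\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the ring structure of the (small) $T$-equivariant {\em quantum $K$-theory} $QK_T(G/P_J)$ of a flag manifold. Here $G$ is a simply-connected simple algebraic group over $\mathbb{C}$, with maximal torus $T$, Borel subgroup $B$, and Dynkin nodes $I=\{1,\ldots,r\}$, while $P_J\supset B$ is the parabolic subgroup attached to $J\subset I$. Lenart, Naito, and Sagaki \cite{LNS} proved a Chevalley formula for an arbitrary weight on the {\em semi-infinite flag manifold} $\QQ$. Through Kato's isomorphism \cite{K1}, it describes the multiplication by divisor classes in $QK_T(G/B)$. In type $A$, they deduced from it a presentation of the non-equivariant ring, as well as polynomial representatives for the Schubert classes. Our goal is to obtain both, equivariantly, for every $G$ and every $J$.

In quantum cohomology, the relations for $G/B$ are the conserved quantities of a Toda lattice, by theorems of Givental--Kim and Kim \cite{GK,Ki}; the case of $G/P_J$ is described by Peterson's theorem (see \cite{Ch}). In quantum $K$-theory, Givental and Lee \cite{GL} proved that the $J$-function of $SL_n/B$ is an eigenfunction of the difference Toda lattice, and conjectured the same for all $G$. Braverman and Finkelberg \cite{BF} proved this conjecture in simply-laced types, and observed that it is false, as stated, in the other types. Difference equations for the $J$-function yield relations in quantum $K$-theory \cite{IMT,ACT1}. Explicit presentations of $QK_T(G/B)$ were established in type $A$ by Maeno, Naito, and Sagaki \cite{MNS1} (see also \cite{KPSZ}), and in type $C$ by Kouno and Naito \cite{KN}. The partial flag manifolds of type $A$ are treated in \cite{GMSZ,GMSXZZ,HK,AHMOX}. For general $G$, the relations in $QK_T(G/B)$ attached to minuscule weights were recently found in \cite{BHIKY}. To our knowledge, no presentation covering all $G/B$, let alone all $G/P_J$, has appeared.

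Our presentation (Theorem~\ref{pres}) is built from the Lax matrix
\[
\mathcal{L}=\varphi_1\begin{pmatrix}x_1&1\\ x_1y_1-1&y_1\end{pmatrix}\cdots
\varphi_r\begin{pmatrix}x_r&1\\ x_ry_r-1&y_r\end{pmatrix}\sigma\,.
\]
If $G$ is simply-laced, then the $\varphi_i:SL_2\to G$ correspond to the simple roots, and $\sigma=1$. Otherwise, the $\varphi_i$ take values in a simply-laced group with a diagram automorphism $\sigma$, and there is one factor for each $\sigma$-orbit of nodes. Let $H_\lambda\in\bZ[x,y]$ be the trace of $\mathcal{L}$ in the representation of highest weight $\lambda$, and set $y_j=0$ for $j\in J$. We prove that
\[
QK_T(G/P_J)\;\cong\;R(T)\bigl[\,x_i\ (i\in I),\ y_i\ (i\notin J)\,\bigr]\big/\bigl(H_{\varpi_k}-\ch V(\varpi_k)\bigm| k\in I\bigr)\,,
\]
where the $V(\varpi_k)$ are the fundamental representations of $G$, and the Novikov variables are $Q_i=1-x_iy_i$. In fact, the $G$-equivariant quantum $K$-theory is the polynomial ring over $\bZ$ in the displayed variables. For $J=\emptyset$, this is the $K$-theory analogue of Kim's theorem. For $J=I$, it is Steinberg's theorem on the cross-section of regular conjugacy classes \cite{St1}, twisted by $\sigma$.

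We first prove the relations in $K_{T\times\mathbb{C}^*}(\QQ)$, where they are given by explicit commuting $q$-difference operators (Theorem~\ref{toda}). The existence of commuting operators attached to $\QQ$ is known: see Orr \cite{O}, who identifies them with the $q$-Toda operators in simply-laced types, and Kato \cite{K3}. The problem is to compute them. We show that the Chevalley formula for arbitrary weights forces these operators to be triangular, and that there is at most one triangular commuting family. We then construct such a family from twisted traces of a quantum Lax operator. For $\sigma=1$, the classical limit of this construction is a Coxeter--Toda lattice in the sense of \cite{HKKR}. The use of commutativity to determine the higher relations goes back to \cite{Ki}. In order to pass from $G/B$ to $G/P_J$, we use Kato's surjection \cite{K2}, as was done in type $A$ in \cite{AHMOX}; we find that its kernel is generated by the $y_j$, $j\in J$.

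We give three applications. First, we construct {\em quantum Grothendieck polynomials} in all types, and prove that they represent the Schubert classes (Theorem~\ref{groth}); for type $A$, see \cite{LM,LNS,MNS2}, and for the analogous construction in quantum cohomology, see \cite{Ma}. Second, we express the three-point $K$-theoretic Gromov--Witten invariants of $G/P_J$ as sums over the solutions of the relations (Theorem~\ref{VI}); this is a $K$-theory version of the Vafa--Intriligator formula, cf.~\cite{ST}. Finally, our operators have the $J$-function of $G/B$ as an eigenfunction (Corollary~\ref{Jfun}), so they provide a corrected form of the Givental--Lee conjecture in non-simply-laced types.

\section{Background on the Chevalley formula and quantum $K$-theory}

\subsection{Root systems}

Let $\fg$ be the Lie algebra of $G$. We denote by $\Phi\supset\Phi^+$ the sets of roots and positive roots, by $\alpha_i$ and $\varpi_i$ the simple roots and fundamental weights, by $P\supset P^+$ the sets of weights and dominant weights, and by $W$ the Weyl group, with identity $e$ and longest element $w_\circ$. We set $\rho:=\sum_i\varpi_i$ and $Q^{\vee,+}:=\sum_i\bZ_{\ge0}\alpha_i^\vee$. We write $\mu=\sum_i\mu_i\varpi_i$ for $\mu\in P$, and $\xi=\sum_i\xi_i\alpha_i^\vee$, $Q^\xi:=\prod_iQ_i^{\xi_i}$ for $\xi\in Q^{\vee,+}$. The group algebra $\bZ[P]$ has the basis $\be^\mu$. For $\lambda\in P^+$, let $\ch_\lambda\in\bZ[P]^W$ be the character of the irreducible module $V(\lambda)$; recall that $\bZ[P]^W$ is the polynomial ring in the $\ch_{\varpi_k}$.

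Let $\mu^+$ be the dominant weight in $W\mu$. For $\lambda,\mu\in P$, we write $\mu\prec\lambda$ if $\mu^+<\lambda^+$ in the dominance order, that is, if $\mu$ is a weight of $V(\lambda^+)$ outside $W\lambda$. This is a strict partial order, in which each weight has finitely many predecessors.

\subsection{The quantum alcove model}

We follow \cite[Section~3.2]{LNS}. The {\em quantum Bruhat graph} on $W$ has an edge $w\to ws_\beta$, for $\beta\in\Phi^+$, if $\ell(ws_\beta)-\ell(w)$ equals $1$ or $1-2\pair{\rho}{\beta^\vee}$; in the second case, it is a {\em quantum edge}. Alcoves are cut out by the hyperplanes $\pair{\cdot}{\beta^\vee}=l$, for $\beta\in\Phi$, $l\in\bZ$, and $A_\circ$ is the fundamental alcove.

For each $\lambda\in P$, fix a shortest sequence of adjacent alcoves $A_\circ=A_0,A_1,\ldots,A_m=A_\circ-\lambda$. Let the wall between $A_{j-1}$ and $A_j$ lie in the hyperplane $\pair{\cdot}{\beta_j^\vee}=-l_j$, where the root $-\beta_j$ points from $A_{j-1}$ to $A_j$, and let $\widehat r_j$ be the reflection in this hyperplane. A subset $A=\{j_1<\cdots<j_s\}$ of $\{1,\ldots,m\}$ is {\em $w$-admissible} if
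\[
w\to ws_{\beta_{j_1}}\to\cdots\to ws_{\beta_{j_1}}\cdots s_{\beta_{j_s}}=:\ed(w,A)
\]
is a path in the quantum Bruhat graph. Let $\CA(w,\lambda)$ be the set of these subsets. Let $n(A)$ be the number of $j\in A$ with $\beta_j\notin\Phi^+$, let $A^-\subset A$ record the quantum edges of the path, and set
\begin{gather*}
\wt(w,A):=-w\widehat r_{j_1}\cdots\widehat r_{j_s}(-\lambda)\,,\qquad
\dn(w,A):=\sum_{j\in A^-}\sgn(\beta_j)\beta_j^\vee\,,\\
\Ht(w,A):=\sum_{j\in A^-}\sgn(\beta_j)\bigl(\pair{\lambda}{\beta_j^\vee}-l_j\bigr)\,.
\end{gather*}
When $w=e$, we omit it from the notation for these statistics.

\subsection{Semi-infinite flag manifolds}

Set $\Bbbk:=\bZ[q,q^{-1}]$. In $K_{T\times\mathbb{C}^*}(\QQ)$, we write $Q^\xi[w]$ for the semi-infinite Schubert class $[\CO_{\QQ(wt_\xi)}]$, and $\sL^\mu$ for the tensor product with $\CO_{\QQ}(-w_\circ\mu)$; see \cite{KNS} and \cite[Section~4]{LNS}. The operators $\sL^\mu$ act term by term on infinite sums, and extend to
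\[
\CK:=\bigoplus_{w\in W}\Bbbk[P][\![Q_1,\ldots,Q_r]\!]\,[w]\;\supset\;K_{T\times\mathbb{C}^*}(\QQ)\,.
\]
Thus we have a $\Bbbk[P]$-linear action on $\CK$ of the $\Bbbk$-algebra $\CH$ with basis $Q^\xi\sL^\mu$ ($\xi\in Q^{\vee,+}$, $\mu\in P$), in which the $Q_i$ commute, and
\[
\sL^\mu\sL^\nu=\sL^{\mu+\nu}\,,\qquad \sL^\mu Q^\xi=q^{-\pair{\mu}{\xi}}Q^\xi\sL^\mu\,.
\]
For $f=\sum_\mu f_\mu\be^\mu$, we write $f(\sL):=\sum_\mu f_\mu\sL^\mu$. For $\lambda\in P$, we set
\begin{equation}\label{defM}
\sM_\lambda:=\Bigl(\,\prod_{i\in I}\ \prod_{k=1}^{\max(\lambda_i,0)}(1-q^{-k}Q_i)\Bigr)\sL^\lambda\,.
\end{equation}

\begin{thm}[{\cite[Theorem~33]{LNS}}]\label{chev}
For all $\lambda\in P$ and $w\in W$, we have
\[
\sM_\lambda[w]=\sum_{A\in\CA(w,\lambda)}(-1)^{n(A)}q^{-\Ht(w,A)}\be^{\wt(w,A)}Q^{\dn(w,A)}[\ed(w,A)]\,.
\]
\end{thm}

The formula in \cite{LNS} is stated for $\sL^\lambda$, and contains an additional sum over tuples of partitions; that sum is the inverse of the product in \eqref{defM}.

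\begin{prop}[{\cite[Proposition~6.4]{KNS}, \cite[Section~2]{O}}]\label{dem}
For $i\in I$, the $\Bbbk[\![Q]\!]$-linear operator $D_i$ on $\CK$ defined by
\[
D_i[w]=[\min(w,s_iw)]\,,\qquad D_i(c\,\kappa)=\frac{c-s_i(c)}{1-\be^{\alpha_i}}\,\kappa+s_i(c)D_i\kappa\qquad(c\in\Bbbk[P][\![Q]\!],\ \kappa\in\CK)
\]
commutes with the action of $\CH$.
\end{prop}

We call $\kappa\in\CK$ {\em invariant} if $D_i\kappa=\kappa$ for all $i\in I$. In this case $D_i(c\,\kappa)=\partial_i(c)\,\kappa$, where $\partial_i:=(1-\be^{\alpha_i})^{-1}(1-\be^{\alpha_i}s_i)$ is the Demazure operator.

\subsection{Quantum $K$-theory}

Let $X=G/P_J$, let $W_J$ and $\Phi_J^+$ be the corresponding Weyl group and set of positive roots, and let $\pi:G/B\to X$ be the projection. We identify $R(T)$ with $\bZ[P]$ by letting $\be^\mu$ be the class of $\mathbb{C}_{-\mu}$; this sign makes Kato's isomorphism $\bZ[P]$-linear. The line bundle $\CO(\mu):=G\times^B\mathbb{C}_{-\mu}$ then restricts to $\be^{w\mu}$ at the fixed point $wB$. Restriction to the base point identifies $K_G(X)$ with $\bZ[P]^{W_J}$; in particular, the classes $[\CO(\mu)]$ form a $\bZ$-basis of $K_G(G/B)$. By \cite{St2,Mc}, $K_G(X)$ is free of rank $|W/W_J|$ over $\bZ[P]^W$, and
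\begin{equation}\label{kunneth}
K_T(X)=\bZ[P]\otimes_{\bZ[P]^W}K_G(X)\,.
\end{equation}
Let $[\CO^w]\in K_T(X)$ be the class of the opposite Schubert variety $X^w:=\ol{B^-wP_J/P_J}$, which depends only on $wW_J$, and let $\chi_X$ be the equivariant Euler characteristic.

The quantum product $\star$ on $K_T(X)[\![Q_i\mid i\notin J]\!]$ is defined in terms of the genus zero $K$-theoretic Gromov--Witten invariants \cite{Le} by
\[
(\!(a\star b,c)\!)=\sum_dQ^d\langle a,b,c\rangle_d\,,\qquad\text{where}\quad(\!(a,b)\!):=\chi_X(ab)+\sum_{d\ne0}Q^d\langle a,b\rangle_d\,.
\]
By \cite{ACT2,K1}, the submodule $QK_T(X):=K_T(X)[Q_i\mid i\notin J]$ is a subring. We work with this polynomial version, from which the power series version is obtained by completion. We also set $QK_G(X):=K_G(X)[Q_i\mid i\notin J]\subset QK_T(X)$. We regard $K_T(G/B)$ as a $\bZ[P]$-submodule of $\CK$ via $[\CO^w]=[w]$, so that setting $q=1$ maps $\CK$ onto $K_T(G/B)[\![Q]\!]$.

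\begin{thm}[Kato]\label{kato}\mbox{}
\begin{enumerate}
\item {\rm (\cite{K1}; see \cite[Section~6.1]{LNS}.)} At $q=1$, the operator $\sL^{-\varpi_i}$ is the quantum multiplication by $[\CO(-\varpi_i)]$.
\item {\rm (\cite{K2}; see also \cite{CL}.)} The pushforward $\pi_*$, extended by $Q_i\mapsto Q_i$ for $i\notin J$ and $Q_j\mapsto1$ for $j\in J$, is a ring homomorphism $QK_T(G/B)\to QK_T(X)$. It sends $[\CO^w]$ to $[\CO^w]$.
\end{enumerate}
\end{thm}

\section{Toda relations for semi-infinite flag manifolds}

\subsection{Twining characters}

We attach to $\fg$ a simply-laced simple Lie algebra $\ti\fg$, with a diagram automorphism $\sigma$. If $\fg$ is simply-laced, then $\ti\fg=\fg$ and $\sigma=1$. Otherwise, we use the following table:
\[
\begin{array}{c||c|c|c|c}
\fg&B_n&C_n&F_4&G_2\\ \hline
\ti\fg&A_{2n-1}&D_{n+1}&E_6&D_4\\ \hline
\text{order of }\sigma&2&2&2&3
\end{array}
\]
Objects attached to $\ti\fg$ carry a tilde. The $\sigma$-orbits in $\ti I$ are indexed by $I$; we choose one node in each orbit, and in this way regard $I$ as a subset of $\ti I$. We have $P=\ti P^\sigma$ and $W=\ti W^\sigma$, where $\varpi_i$ (resp., $\alpha_i$) is the sum of the $\ti\varpi_j$ (resp., $\ti\alpha_j$) over the orbit of $i$. For $\nu\in\ti P$ and $i\in I$, we set $\nu_i:=\pair{\nu}{\ti\alpha_i^\vee}$; this agrees with the earlier notation if $\nu\in P$.

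For $\lambda\in P^+$, the irreducible $\ti\fg$-module $\ti V(\lambda)$ has a unique linear automorphism $\sigma$ which fixes the highest weight vector and satisfies $\sigma(am)=\sigma(a)\sigma(m)$ for $a\in\ti\fg$. Jantzen's twining character formula \cite{Ja} (see also \cite{FSS}) states that
\begin{equation}\label{jantzen}
\sum_{\mu\in P}\tr\bigl(\sigma\bigm|\ti V(\lambda)_\mu\bigr)\,\be^\mu=\ch_\lambda\,.
\end{equation}

\begin{lem}\label{diag}
Let $M=\bigoplus_{\nu\in\ti P}M_\nu$ be a finite-dimensional vector space with an automorphism $\sigma$ such that $\sigma M_\nu=M_{\sigma\nu}$. For $i\in I$, let $g_i$ be an endomorphism of $M$, with entries in an arbitrary algebra, whose homogeneous components have degrees in $\bZ\ti\alpha_i$. If $g_i^0$ is the component of degree $0$, then
\[
\tr(g_1\cdots g_r\sigma\mid M)=\sum_{\mu\in P}\tr(g_1^0\cdots g_r^0\sigma\mid M_\mu)\,.
\]
\end{lem}

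\begin{proof}
Components of degrees $n_i\ti\alpha_i$ contribute to the diagonal block $M_\nu$ only if $\nu-\sigma\nu=\sum_{i\in I}n_i\ti\alpha_i$. Summation over the powers of $\sigma$ annihilates the left-hand side, and sends $\ti\alpha_i$ to a positive multiple of $\alpha_i$. Hence all $n_i$ vanish, and $\sigma\nu=\nu$.
\end{proof}

\subsection{The Lax matrix and the relations}

Let $S:=\bZ[x_1,\ldots,x_r,y_1,\ldots,y_r]$, and set
\[
Q_i:=1-x_iy_i\,,\qquad m_\mu:=\prod_{i\in I}x_i^{\max(\mu_i,0)}y_i^{\max(-\mu_i,0)}\quad(\mu\in P)\,.
\]
The monomials $m_\mu$ form a basis of $S$ over $\bZ[Q]$. We have a specialization homomorphism $h\mapsto\ol h$ from $\CH$ to $S[y_1^{-1},\ldots,y_r^{-1}]=\bZ[Q][y^{\pm1}]$, given by $q\mapsto1$, $Q_i\mapsto Q_i$, and $\sL^{-\varpi_i}\mapsto y_i$. Note that $\ol{\sM}_\mu=m_\mu$.

\begin{dfn}
Let $\ti G$ be the simply-connected group with Lie algebra $\ti\fg$, and let $\varphi_i:SL_2\to\ti G$ correspond to $\ti\alpha_i$. We define
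\[
g_i:=\varphi_i\begin{pmatrix}x_i&1\\-Q_i&y_i\end{pmatrix},\qquad\mathcal{L}:=g_1\cdots g_r\,\sigma\,,\qquad
H_\lambda:=\tr\bigl(\mathcal{L}\bigm|\ti V(\lambda)\bigr)\quad(\lambda\in P^+)\,.
\]
\end{dfn}

Since $\ti V(\lambda)$, $\varphi_i$, and $\sigma$ are defined over $\bZ$, we have $H_\lambda\in S$.

In order to quantize $H_\lambda$, we set $q=v^{-2}$. Let $U_v(\ti\fg)$ be the quantized enveloping algebra over $\mathbb{Q}(v)$, with the usual generators $E_j,F_j,K_j^{\pm1}$, and with the coproduct
\[
E_j\mapsto E_j\otimes1+K_j\otimes E_j\,,\qquad F_j\mapsto F_j\otimes K_j^{-1}+1\otimes F_j\,,\qquad K_j\mapsto K_j\otimes K_j\,.
\]
We write $[k]_v:=(v^k-v^{-k})/(v-v^{-1})$ and $E_j^{(k)}:=E_j^k/[k]_v!$, and similarly for $F_j$. The irreducible module $\ti V_v(\lambda)$ has an automorphism $\sigma$ defined as above. For $\lambda\in P^+$, we set
\begin{equation}\label{defH}
\sH_\lambda:=\sum_{\mu\in P}\ \sum_{\xi\in Q^{\vee,+}}(-1)^{\pair{\rho}{\xi}}v^{\pair{\mu+\rho}{\xi}}
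\tr\Bigl(E_1^{(\xi_1)}F_1^{(\xi_1)}\cdots E_r^{(\xi_r)}F_r^{(\xi_r)}\sigma\Bigm|\ti V_v(\lambda)_\mu\Bigr)\,Q^\xi\sL^\mu\,.
\end{equation}
This sum is finite. The divided powers and $\sigma$ preserve Lusztig's integral form of $\ti V_v(\lambda)$. Hence the traces lie in $\bZ[v,v^{-1}]$, and specialize at $v=1$ to the corresponding traces on $\ti V(\lambda)$. We extend the map $h\mapsto\ol h$ by $v\mapsto1$.

\begin{lem}\label{classical}
We have $\ol{\sH}_\lambda=H_\lambda$.
\end{lem}

\begin{proof}
From the factorization
\[
\begin{pmatrix}x_i&1\\-Q_i&y_i\end{pmatrix}=
\begin{pmatrix}1&y_i^{-1}\\0&1\end{pmatrix}
\begin{pmatrix}y_i^{-1}&0\\0&y_i\end{pmatrix}
\begin{pmatrix}1&0\\-Q_iy_i^{-1}&1\end{pmatrix},
\]
we see that $g_i^0$ acts on $\ti V(\lambda)_\mu$ as $y_i^{-\mu_i}\sum_k(-Q_i)^kE_i^{(k)}F_i^{(k)}$. It remains to apply Lemma~\ref{diag}.
\end{proof}

We can now state the relations for the semi-infinite flag manifold.

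\begin{thm}\label{toda}
The elements $\sH_\lambda$, for $\lambda\in P^+$, lie in $\CH$ and commute with each other. In $K_{T\times\mathbb{C}^*}(\QQ)$, we have
\[
\sH_\lambda[e]=\ch_\lambda\cdot\,[e]\,.
\]
\end{thm}

\section{Proof of Theorem~\ref{toda}}

Let $\bF$ be an algebraic closure of $\mathbb{Q}(v)$, and set $\CH_\bF:=\bF\otimes_\Bbbk\CH$.

\begin{dfn}
A ring homomorphism $\Theta:\bZ[P]^W\to\CH_\bF$ is {\em triangular} if, for all $\lambda\in P^+$, the following hold:
\begin{enumerate}
\item[(T1)] $\Theta(\ch_\lambda)\equiv\ch_\lambda(\sL)$ modulo the ideal $(Q_1,\ldots,Q_r)$;
\item[(T2)] $\Theta(\ch_\lambda)-\sum_{\mu\in W\lambda}\sM_\mu$ lies in $\sum_{\mu\prec\lambda}\bF[Q]\,\sL^\mu$.
\end{enumerate}
\end{dfn}

We construct one triangular homomorphism from the Chevalley formula, and another one from \eqref{defH}. We then show that they must coincide.

\subsection{The quantization map}

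For $\lambda\in P$, let $\CC(\lambda)$ be the set of non-empty $A\in\CA(e,\lambda)$ such that $\ed(A)=e$.

\begin{lem}\label{loops}
If $A\in\CC(\lambda)$, then $\dn(A)\ne0$ and $\wt(A)\prec\lambda$.
\end{lem}

\begin{proof}
A non-trivial closed path contains an edge which decreases the length, so $\dn(A)\ne0$.

Let $A=\{j_1<\cdots<j_s\}$, $\mu:=\wt(A)$, and $\widehat r:=\widehat r_{j_1}\cdots\widehat r_{j_s}$, so that $\widehat r(-\lambda)=-\mu$. The fixed sequence of alcoves corresponds to a reduced word for the element $g$ of the affine reflection group such that $gA_\circ=A_\circ-\lambda$. The element $\widehat rg$ is obtained by omitting the letters in positions $j_1,\ldots,j_s$, so $\widehat rg<g$ in the Bruhat order. Hence $\widehat r$ is a product of reflections which, applied successively to $gA_\circ$, each reflect the current alcove in a hyperplane separating it from $A_\circ$.

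We follow the vertex $-\lambda$ of $gA_\circ$ through these reflections. If $\nu$ is its current image and the hyperplane is $\pair{\cdot}{\beta^\vee}=l$, then $l$ lies weakly between $0$ and $\pair{\nu}{\beta^\vee}$. Thus the next image $\nu-(\pair{\nu}{\beta^\vee}-l)\beta$ lies on the $\beta$-string between $\nu$ and $s_\beta\nu$. Since the set of weights of $V(\lambda^+)^*$ is saturated, it contains $-\mu$. Therefore $\mu^+\le\lambda^+$.

The linear part of $\widehat r$ is $\ed(A)=e$, so $\widehat r$ is a translation, and $\widehat rgA_\circ=A_\circ-\mu$. Counting the hyperplanes which separate an alcove from $A_\circ$, we obtain
\[
\sum_{\beta\in\Phi^+}|\pair{\mu}{\beta^\vee}|=\ell(\widehat rg)<\ell(g)=\sum_{\beta\in\Phi^+}|\pair{\lambda}{\beta^\vee}|\,.
\]
These sums are constant on $W$-orbits, so $\mu\notin W\lambda$.
\end{proof}

By Lemma~\ref{loops}, we can define an additive map $\Theta:\bZ[P]\to\CH$, called the {\em quantization map}, by the finite recursion
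\begin{equation}\label{rec}
\Theta(\be^\lambda):=\sM_\lambda-\sum_{A\in\CC(\lambda)}(-1)^{n(A)}q^{-\Ht(A)}Q^{\dn(A)}\,\Theta(\be^{\wt(A)})\,.
\end{equation}

\begin{prop}\label{quant}
For every $\lambda\in P$, we have in $\CK$:
\begin{equation}\label{Mexp}
\sM_\lambda[e]=[\CO(\lambda)]+\sum_{A\in\CC(\lambda)}(-1)^{n(A)}q^{-\Ht(A)}Q^{\dn(A)}\,[\CO(\wt(A))]\,.
\end{equation}
Consequently, $\Theta(\be^\lambda)[e]=[\CO(\lambda)]$.
\end{prop}

\begin{proof}
Let $\kappa=\sum_wc_w[w]$ be invariant. If $s_iw>w$, then the coefficient of $[w]$ in the equation $D_i\kappa=\kappa$ gives $\partial_i(c_w)+s_i(c_{s_iw})=c_w$. By induction on the length, $\kappa$ is determined by $c_e$.

The class $[e]$ is invariant, and hence so is $\sM_\mu[e]$, by Proposition~\ref{dem}. The term of degree $0$ in $Q$ of $\sM_\mu[e]$ is then invariant as well. By Theorem~\ref{chev}, this term does not involve $q$, and its coefficient of $[e]$ is $\be^\mu$. By Theorem~\ref{kato}~(1), it equals $[\CO(\mu)]$, since $\star$ reduces to the tensor product at $Q=0$. Thus both sides of \eqref{Mexp} are invariant. They have the same coefficient of $[e]$, again by Theorem~\ref{chev}, so they are equal. The last assertion follows from \eqref{rec} and \eqref{Mexp} by induction on $\prec$.
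\end{proof}

\begin{cor}\label{tri1}
We have $\Theta(f)[e]=f\cdot[e]$ for $f\in\bZ[P]^W$, and the restriction of $\Theta$ to $\bZ[P]^W$ is a triangular homomorphism.
\end{cor}

\begin{proof}
If $f=\sum_\mu f_\mu\be^\mu$ is $W$-invariant, then $\sum_\mu f_\mu[\CO(\mu)]=f\cdot[e]$ in $K_T(G/B)$. This gives the first assertion. Since $\CH$ acts $\bZ[P]$-linearly, it follows that $\Theta(f)\Theta(g)[e]=\Theta(fg)[e]$ for $f,g\in\bZ[P]^W$.

The map $h\mapsto h[e]$ is injective on $\CH$. Indeed, if $h=\sum_\xi Q^\xi h_\xi(\sL)$ and $\xi$ is minimal with $h_\xi\ne0$, then the coefficient of $Q^\xi[e]$ in $h[e]$ is $h_\xi$. Hence $\Theta$ is multiplicative on $\bZ[P]^W$. Properties (T1) and (T2) follow from \eqref{rec} and the two assertions of Lemma~\ref{loops}.
\end{proof}

\subsection{The quantum Lax operator}

We adjoin to $\mathbb{Q}(v)\otimes_\Bbbk\CH$ commuting square roots $Q_i^{1/2}$, subject to $\sL^\mu Q_i^{1/2}=v^{\mu_i}Q_i^{1/2}\sL^\mu$, and we set $p_i:=Q_i^{1/2}\sL^{\varpi_i}$. Then
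\begin{equation}\label{prel}
\sL^{\varpi_i}p_i=v\,p_i\sL^{\varpi_i}\,,\qquad p_i^{2k}=v^{k(2k-1)}Q_i^k\sL^{2k\varpi_i}\,.
\end{equation}
Let $\exp_\pm(a):=\sum_{k\ge0}v^{\mp k(k-1)/2}a^k/[k]_v!$. By the quantum binomial theorem, we have
\begin{equation}\label{qexp}
\exp_\pm(a+b)=\exp_\pm(a)\exp_\pm(b)\qquad\text{if }\ ba=v^{\pm2}ab\,.
\end{equation}

Let $M$ be a finite-dimensional $U_v(\ti\fg)$-module of type $1$. For $i\in I$, we define the following endomorphism of $M$, with entries in the subalgebra generated by $Q_i^{1/2}$ and $\sL^{\pm\varpi_i}$:
\[
\sg_i^M:=\exp_+(E_ip_i)\;\sC_i\;\exp_-(-v^2F_ip_i)\,,
\]
where $\sC_i$ acts on the weight space $M_\nu$ as $\sL^{\nu_i\varpi_i}$. This is a specialization of the Gauss decomposition of the universal $T$-matrix of quantum $SL_2$, cf.~\cite{FG}. We verify the property that we need. On $M\otimes N$, we mark operators acting on the first and on the second factor by one and two primes, respectively.

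\begin{lem}\label{grouplike}
We have $\sg_i^{M\otimes N}=(\sg_i^M)'\,(\sg_i^N)''$.
\end{lem}

\begin{proof}
We drop the index $i$. By the formulas for the coproduct and \eqref{qexp}, the left-hand side is
\[
\exp_+(E'p)\exp_+(K'E''p)\;\sC'\sC''\;\exp_-\bigl(-v^2F'(K'')^{-1}p\bigr)\exp_-(-v^2F''p)\,.
\]
By \eqref{prel}, we have $K'E''p\,\sC'=\sC'E''p$ and $\sC''F'(K'')^{-1}p=F'p\,\sC''$. So the above product equals
\[
\exp_+(E'p)\,\sC'\,\exp_+(E''p)\exp_-(-v^2F'p)\,\sC''\exp_-(-v^2F''p)\,.
\]
The two middle exponentials commute, and exchanging them gives the right-hand side.
\end{proof}

\begin{prop}\label{tri2}
The additive map $\ch_\lambda\mapsto\sH_\lambda$ is a triangular homomorphism.
\end{prop}

\begin{proof}
We start with (T1). The trace of $\sigma$ on $\ti V_v(\lambda)_\mu$ is a sum of roots of unity, so it does not depend on $v$. Hence, by \eqref{jantzen}, the terms with $\xi=0$ in \eqref{defH} add up to $\ch_\lambda(\sL)$.

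For (T2), let $\mu\in P$ be a weight of $\ti V_v(\lambda)$. Then so is $\mu^+$, because $W\subset\ti W$. Thus $\lambda-\mu^+$ is a $\sigma$-invariant sum of simple roots of $\ti\fg$, that is, a sum of simple roots of $\fg$. So either $\mu\prec\lambda$ or $\mu\in W\lambda$. In the latter case, the weight space is a line, on which $\sigma$ acts trivially by \eqref{jantzen}. This line is annihilated by $E_i$ if $\mu_i\ge0$, and by $F_i$ if $\mu_i\le0$. Hence $E_i^{(k)}F_i^{(k)}$ acts on it as the quantum binomial coefficient $\genfrac{[}{]}{0pt}{}{n}{k}_v$, where $n=\max(\mu_i,0)$. Since
\[
\sum_{k=0}^n(-1)^kv^{k(n+1)}\genfrac{[}{]}{0pt}{}{n}{k}_vQ_i^k=\prod_{k=1}^n(1-v^{2k}Q_i)\,,
\]
the contribution of $\mu$ to \eqref{defH} is $\sM_\mu$. This proves (T2).

It remains to prove multiplicativity. For a module $M$ with a compatible automorphism $\sigma$, set $\sH(M):=\tr(\sg_1^M\cdots\sg_r^M\sigma\mid M)$. By \eqref{prel}, the component of degree $0$ of $\sg_i^M$ acts on $M_\nu$ as
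\[
\sum_{k\ge0}(-v^2)^kE_i^{(k)}F_i^{(k)}\,p_i^k\,\sL^{(\nu_i-2k)\varpi_i}p_i^k=\sum_{k\ge0}(-1)^kv^{k(\nu_i+1)}E_i^{(k)}F_i^{(k)}\,Q_i^k\sL^{\nu_i\varpi_i}\,.
\]
Therefore, Lemma~\ref{diag} gives $\sH(\ti V_v(\lambda))=\sH_\lambda$. For $i\ne j$, the entries of $\sg_i^M$ commute with those of $\sg_j^N$. So Lemma~\ref{grouplike} implies that
\[
\sg_1^{M\otimes N}\cdots\sg_r^{M\otimes N}(\sigma\otimes\sigma)=(\sg_1^M\cdots\sg_r^M\sigma)'\,(\sg_1^N\cdots\sg_r^N\sigma)''\,,
\]
and hence $\sH(M\otimes N)=\sH(M)\sH(N)$.

Now decompose $\ti V_v(\lambda)\otimes\ti V_v(\mu)$ as $\bigoplus_{\nu\in\ti P^+}\ti V_v(\nu)\otimes Y_\nu$, where $Y_\nu$ is the space of highest weight vectors of weight $\nu$. The $\sg_i$ preserve the summands. Since $\sigma$ is a Hopf algebra automorphism, $\sigma\otimes\sigma$ maps the summand indexed by $\nu$ to the one indexed by $\sigma\nu$; if $\sigma\nu=\nu$, it acts on this summand as $\sigma\otimes(\sigma\otimes\sigma)|_{Y_\nu}$. Thus
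\[
\sH_\lambda\sH_\mu=\sum_{\nu\in P^+}c_\nu\sH_\nu\,,\qquad c_\nu:=\tr(\sigma\otimes\sigma\mid Y_\nu)\,.
\]
Reducing modulo $(Q_1,\ldots,Q_r)$ and using (T1), we find that $\ch_\lambda\ch_\mu=\sum_\nu c_\nu\ch_\nu$, with the same coefficients. This concludes the proof.
\end{proof}

\subsection{Uniqueness of triangular homomorphisms}

\begin{prop}\label{rigid}
There is at most one triangular homomorphism $\bZ[P]^W\to\CH_\bF$.
\end{prop}

\begin{proof}
Assume that $\Theta_1\ne\Theta_2$ are triangular. Let $\xi\in Q^{\vee,+}$ be minimal such that $Q^\xi$ occurs in $\Theta_1(f)-\Theta_2(f)$ for some $f$; by (T1), we have $\xi\ne0$. Write the corresponding term as $Q^\xi\,\delta(f)(\sL)$, which defines a non-zero map $\delta:\bZ[P]^W\to\bF[P]$.

Consider the torus $T_\bF:=\operatorname{Hom}(P,\bF^\times)$, and its element $a:\mu\mapsto q^{-\pair{\mu}{\xi}}$; note that $a\ne1$. For a function $f\in\bF[P]$ on $T_\bF$, let $f^a(t):=f(at)$. Then $f(\sL)Q^\xi=Q^\xi f^a(\sL)$. We compare the coefficients of $Q^\xi$ in the two identities $[\Theta_1(f),\Theta_1(g)]=0$ and $[\Theta_2(f),\Theta_2(g)]=0$. By the minimality of $\xi$, the products of two terms of non-zero degree in $Q$ contribute equally to both. What remains is
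\begin{equation}\label{cocycle}
(f^a-f)\,\delta(g)=(g^a-g)\,\delta(f)\qquad\text{for all }f,g\in\bZ[P]^W\,.
\end{equation}
For $0\ne\lambda\in P^+$, we have $\ch_\lambda^a\ne\ch_\lambda$, because $W\lambda$ spans $P\otimes\mathbb{Q}$.

Assume first that there is a non-zero minuscule weight $\lambda\in P^+$. There is no $\mu\prec\lambda$, so $\delta(\ch_\lambda)=0$ by (T2). Then \eqref{cocycle} with $f=\ch_\lambda$ gives $\delta=0$, which is a contradiction.

We are left with the types $E_8$, $F_4$, and $G_2$. Let $\lambda$ be the highest short root, and $f:=\ch_\lambda$. The only weight $\mu\prec\lambda$ is $0$, so $\delta(f)\in\bF$ by (T2), and $\delta(f)\ne0$ by \eqref{cocycle}. Hence $f^a-f$ divides $g^a-g$ for every $g\in\bZ[P]^W$. Let $Z$ be an irreducible component of the hypersurface $\{f^a=f\}$ in $T_\bF$. Invariant functions separate $W$-orbits, so $at\in Wt$ for all $t\in Z$. By irreducibility, there is a single $w\in W$ such that $Z$ lies in the fiber over $a$ of the homomorphism $t\mapsto w(t)t^{-1}$. The codimension of this fiber is the rank of $w-1$, and $w\ne e$ since $a\ne1$. Therefore, $w$ is a reflection $s_\beta$, and
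\[
a=\beta^\vee(\beta(t))^{-1}\qquad\text{for all }t\in Z\,.
\]
It follows that $\be^\beta$ is constant on $Z$. As $q$ is not a root of unity, it also follows that $\xi\in\mathbb{Q}\beta^\vee$, so $\pm\beta$ is the same for all components $Z$. By the Nullstellensatz, $f^a-f$ divides a non-zero polynomial in $\be^\beta$. Hence its Newton polytope lies on a line.

On the other hand, the support of $f^a-f$ consists of all the short roots not orthogonal to $\xi$. Let $\gamma$ be one of them. In the three types considered, $\gamma$ is a sum of two short roots, and one of these, say $\gamma'$, is not orthogonal to $\xi$. The four points $\pm\gamma,\pm\gamma'$ do not lie on a line, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~{\rm\ref{toda}}]
By Corollary~\ref{tri1} and Propositions~\ref{tri2} and \ref{rigid}, we have $\sH_\lambda=\Theta(\ch_\lambda)$. All the assertions now follow from Corollary~\ref{tri1}.
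\end{proof}

\begin{rema}
The proof shows that $\sH_\lambda$ and $H_\lambda$ depend neither on the ordering of $I$ nor on the choice of representatives for the $\sigma$-orbits.
\end{rema}

\section{The quantum $K$-theory of flag manifolds}

\subsection{Main results}

Let $J\subset I$ be arbitrary, and $X=G/P_J$. We set
\[
S_J:=S/(y_j\mid j\in J)=\bZ[\,x_i\ (i\in I),\ y_i\ (i\notin J)\,]\,,
\]
and we keep the notation $H_\lambda$ for the image of this polynomial in $S_J$. Both in $S_J$ and in $QK_T(X)$, we understand that $Q_j=1$ for $j\in J$. Let $\psi_J:S_J\to QK_T(X)$ be the ring homomorphism defined by
\begin{equation}\label{gens}
x_i\mapsto\sum_{A\in\CA(e,\varpi_i)}\be^{\wt(A)}Q^{\dn(A)}[\CO^{\ed(A)}]\quad(i\in I)\,,\qquad
y_i\mapsto[\CO_X(-\varpi_i)]\quad(i\notin J)\,.
\end{equation}
By Theorem~\ref{chev} and \eqref{Mexp}, in which $n(A)=0$ for a dominant weight, we can also write
\begin{equation}\label{xbundle}
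\psi_J(x_i)=\pi_*[\CO(\varpi_i)]+\sum_{A\in\CC(\varpi_i)}Q^{\dn(A)}\,\pi_*[\CO(\wt(A))]\,.
\end{equation}
Thus $\psi_J(x_i)$ is the class of an irreducible homogeneous vector bundle plus lower terms, and the latter are absent if $\varpi_i$ is minuscule. The following is the main result of the paper.

\begin{thm}\label{pres}
Let $X=G/P_J$ be an arbitrary flag manifold.
\begin{enumerate}
\item The map $\psi_J$ is an isomorphism from the polynomial ring $S_J$ onto $QK_G(X)$. It sends $1-x_iy_i$ to $Q_i$ for $i\notin J$, and $H_\lambda$ to $\ch_\lambda$ for $\lambda\in P^+$.
\item The map $\psi_J$ induces an isomorphism of $\bZ[P]$-algebras
\[
\bZ[P]\bigl[\,x_i\ (i\in I),\ y_i\ (i\notin J)\,\bigr]\big/\bigl(H_{\varpi_k}-\ch_{\varpi_k}\bigm|k\in I\bigr)\;\xrightarrow{\ \sim\ }\;QK_T(X)\,.
\]
\item The non-equivariant ring $QK(X)$ is isomorphic to $S_J/(H_{\varpi_k}-\dim V(\varpi_k)\mid k\in I)$.
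\end{enumerate}
\end{thm}

\begin{proof}
We first prove (1) for $J=\emptyset$. The class $[\CO(-\varpi_i)]$ is invertible in the ring $(K_T(G/B)[\![Q]\!],\star)$, since it is invertible at $Q=0$. So there is a $\bZ[Q]$-algebra homomorphism $\psi$ from $\bZ[Q][y^{\pm1}]\supset S$ to this ring, with $\psi(y_i)=[\CO(-\varpi_i)]$. By Theorem~\ref{kato}~(1), we have
\[
\psi(\ol h)=h[e]\big|_{q=1}\qquad\text{for all }h\in\CH\,.
\]
Taking $h=\sM_{\varpi_i}$, we see from Theorem~\ref{chev} that $\psi$ restricts to $\psi_\emptyset$ on $S$. Taking $h=\sH_\lambda$, we obtain $\psi(H_\lambda)=\ch_\lambda$, by Lemma~\ref{classical} and Theorem~\ref{toda}. Taking $h=\sM_\lambda$, we deduce from \eqref{Mexp} and Lemma~\ref{loops} that
\[
\psi(m_\lambda)\in[\CO(\lambda)]+\sum_{\mu\prec\lambda}\bZ[Q]\,[\CO(\mu)]\,.
\]
The $m_\lambda$ form a $\bZ[Q]$-basis of $S$, and the $[\CO(\lambda)]$ form a $\bZ[Q]$-basis of $QK_G(G/B)$. Each weight has finitely many predecessors, so $\psi$ maps $S$ bijectively onto $QK_G(G/B)$.

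Now let $J$ be arbitrary. By Theorem~\ref{kato}~(2), the composite $\pi_*\circ\psi_\emptyset$ is a ring homomorphism. Its image is $QK_G(X)$, because $\pi_*\pi^*$ is the identity of $K_G(X)$. For $j\in J$, the map $\pi$ factors through the $\mathbb{P}^1$-bundle $G/B\to G/P_{\{j\}}$, on whose fibers $\CO(-\varpi_j)$ has degree $-1$. Hence $\pi_*[\CO(-\varpi_j)]=0$. Thus $\pi_*\circ\psi_\emptyset$ factors through a surjection $S_J\to QK_G(X)$. This surjection is $\psi_J$, and it has the stated values on $1-x_iy_i$ and $H_\lambda$.

The ring $QK_G(X)$ is finite and free over its subring
\[
R:=\bZ[P]^W[Q_i\mid i\notin J]\,.
\]
Its Krull dimension is therefore $1+r+|I\setminus J|$, which is also the dimension of the domain $S_J$. A proper quotient of $S_J$ has smaller dimension, so $\psi_J$ is injective. This proves (1).

By \eqref{kunneth} and (1), we have $QK_T(X)=\bZ[P]\otimes_{\bZ[P]^W}S_J$, where $\ch_{\varpi_k}$ acts on $S_J$ as $H_{\varpi_k}$. Since the $\ch_{\varpi_k}$ generate $\bZ[P]^W$, this is (2). Part (3) follows by the specialization $\be^\mu\mapsto1$.
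\end{proof}

\begin{rema}
By Theorem~\ref{pres}, the kernel of Kato's surjection $QK_T(G/B)\to QK_T(G/P_J)$ is generated by the classes $[\CO(-\varpi_j)]$, $j\in J$. Moreover, the spectra of the rings $QK_G(G/P_J)$ are the coordinate subspaces $\{y_j=0\mid j\in J\}$ of a single affine space of Lax matrices. The smallest of them, for $J=I$, is the Steinberg cross-section, twisted by $\sigma$.
\end{rema}

\begin{exa}
If $\lambda$ is minuscule, then $H_\lambda=\sum_{\mu\in W\lambda}m_\mu$ by (T2). For $J=\emptyset$, these are the relations of \cite{BHIKY}, which in type $A$ are those of \cite{MNS1}.

Next, let $\fg$ be simply-laced, with highest root $\theta$. On the zero weight space of the adjoint representation, $g_i^0$ acts by $h\mapsto h-Q_i\,\alpha_i(h)\,\alpha_i^\vee$. Since the Dynkin diagram is a tree, we obtain
\[
H_\theta=\sum_{\alpha\in\Phi}m_\alpha+r-2\sum_{i\in I}Q_i+\sum_{\{i,j\}\text{ an edge}}Q_iQ_j\,.
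\]
For instance, this polynomial equals $248$ in $QK(E_8/P_J)$, for every $J$.
\end{exa}

\begin{exa}
Let $\fg$ be of type $G_2$, with $\alpha_1$ short. Then $\ti V(\varpi_1)$ is the adjoint representation of type $D_4$, and the above computation, now with $\sigma$ of order $3$, gives
\[
H_{\varpi_1}=x_1+y_1+x_1y_2+y_1x_2+x_1^2y_2+y_1^2x_2+1-2Q_1+Q_1Q_2\,.
\]
The second polynomial is
\begin{align*}
H_{\varpi_2}={}&x_2+y_2+x_1^3y_2+y_1^3x_2+x_1^3y_2^2+y_1^3x_2^2+x_1^2y_2+y_1^2x_2\\
&+(1-3Q_1+Q_1Q_2)(x_1y_2+y_1x_2)+(1-3Q_1+2Q_1Q_2)(x_1+y_1)\\
&+2-2Q_1-2Q_2+Q_1Q_2\,.
\end{align*}
It is most easily found from the identity $[\sH_{\varpi_1},\sH_{\varpi_2}]=0$. To first order in $q-1$, this identity says that $\{H_{\varpi_1},H_{\varpi_2}\}=0$ for the Poisson bracket with $\{x_i,y_j\}=\delta_{ij}Q_i$ and $\{x_i,x_j\}=\{y_i,y_j\}=0$. That equation determines $H_{\varpi_2}$ from its value at $Q=0$. Thus
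\[
QK(G_2/B)\cong\bZ[x_1,x_2,y_1,y_2]/(H_{\varpi_1}-7,\ H_{\varpi_2}-14)\,.
\]
Setting $y_2=0$ (resp., $y_1=0$) gives the quantum $K$-theory of the five-dimensional quadric (resp., of the adjoint variety of type $G_2$).
\end{exa}

\subsection{Quantum Grothendieck polynomials}

We first fix classical representatives for the Schubert classes, by a standard Bezoutian construction. Let $z^\mu$, $\mu\in P$, be the basis of a second copy of $\bZ[P]$. An element $\sum_\mu c_\mu z^\mu$ of $\bZ[P]\otimes\bZ[P]$ is said to represent the class $\sum_\mu c_\mu[\CO(\mu)]\in K_T(G/B)$. The restriction of this class to $wB$ is obtained by the substitution $z^\mu=\be^{w\mu}$. Since $\ch_{\varpi_k}(z)-\ch_{\varpi_k}$ vanishes under all these substitutions, we can write
\begin{equation}\label{bez}
\ch_{\varpi_k}(z)-\ch_{\varpi_k}=\sum_{i\in I}b_{ki}\,\bigl(1-\be^{w_\circ\varpi_i}z^{-\varpi_i}\bigr)\,,\qquad b_{ki}\in\bZ[P]\otimes\bZ[P]\,;
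\end{equation}
explicit $b_{ki}$ are obtained by substituting $z^{\varpi_i}=\be^{w_\circ\varpi_i}$ for one $i$ at a time, and telescoping.

\begin{dfn}
Set $\fG_{w_\circ}:=\be^\rho\det(b_{ki})$, and $\fG_{s_iw}:=\partial_i\fG_w$ whenever $s_iw<w$, where $\partial_i$ acts on the coefficients $c_\mu$. The {\em quantum Grothendieck polynomial} $\fG_w^Q\in\bZ[P][x,y]$ is obtained from $\fG_w$ by replacing each $z^\mu$ with the polynomial $\ol{\Theta(\be^\mu)}\in S$ given by \eqref{rec}.
\end{dfn}

This is well-defined because the $\partial_i$ satisfy the braid relations. Note that $\fG^Q_{s_iw}=\partial_i\fG^Q_w$ for $s_iw<w$, so that only $\fG_{w_\circ}$ needs to be quantized.

\begin{thm}\label{groth}
For all $J\subset I$ and $w\in W$, the polynomial $\fG^Q_w$, with $y_j=0$ for $j\in J$, represents the Schubert class $[\CO^w]\in QK_T(G/P_J)$ under the isomorphism of Theorem~{\rm\ref{pres}~(2)}.
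\end{thm}

\begin{proof}
Let $\vartheta_i$ be the derivation of $\bZ[P]$ given by $\vartheta_i\be^\mu=\mu_i\be^\mu$. We have the classical identity
\begin{equation}\label{jac}
\det(\vartheta_i\ch_{\varpi_k})_{i,k\in I}=\be^\rho\prod_{\alpha\in\Phi^+}(1-\be^{-\alpha})\,,
\end{equation}
as the left-hand side is $W$-anti-invariant, with highest term $\be^\rho$.

Under the substitution $z^\mu=\be^{w\mu}$ with $w\ne w_\circ$, equation \eqref{bez} exhibits a non-zero vector in the kernel of $(b_{ki})$, so $\fG_{w_\circ}$ vanishes. For $w=w_\circ$, differentiating \eqref{bez} shows that $b_{ki}$ becomes $w_\circ(\vartheta_i\ch_{\varpi_k})$, so $\fG_{w_\circ}$ becomes $\prod_{\alpha\in\Phi^+}(1-\be^\alpha)$. These are the restrictions of the point class $[\CO^{w_\circ}]$ to the fixed points, and hence $\fG_{w_\circ}$ represents this class.

The classes $[\CO(\mu)]$ are invariant, by the proof of Proposition~\ref{quant}. So, by applying the operators $D_i$, we see that $\fG_w$ represents $[\CO^w]$ for all $w$. By Proposition~\ref{quant}, the map $\psi_\emptyset$ sends $\ol{\Theta(\be^\mu)}$ to $[\CO(\mu)]$. This proves the theorem for $J=\emptyset$. The general case follows by applying $\pi_*$.
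\end{proof}

\subsection{A Vafa--Intriligator formula}

Consider the following derivations of $S_J$, which annihilate the Novikov variables:
\[
\nabla_i:=x_i\frac{\partial}{\partial x_i}-y_i\frac{\partial}{\partial y_i}\quad(i\notin J)\,,\qquad\nabla_j:=\frac{\partial}{\partial x_j}\quad(j\in J)\,.
\]
Set $\Delta:=\det(\nabla_iH_{\varpi_k})_{i,k\in I}$. Let $\Sigma$ be the set of solutions $(x,y)$ of the equations
\begin{equation}\label{bethe}
H_{\varpi_k}(x,y)=\ch_{\varpi_k}\quad(k\in I)\,,\qquad 1-x_iy_i=Q_i\quad(i\notin J)
\end{equation}
in an algebraic closure of the fraction field of $\bZ[P][Q_i\mid i\notin J]$. By Theorem~\ref{pres}, $S_J$ is a domain of characteristic $0$ which is free of rank $|W/W_J|$ over $R$. So $\Sigma$ consists of $|W/W_J|$ reduced points, and we can view elements of $QK_T(X)$ as functions on $\Sigma$. For Schubert classes, these functions are given by Theorem~\ref{groth}.

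\begin{thm}\label{VI}
Let $X=G/P_J$. For all $a,b,c\in K_T(X)$, we have
\[
\sum_dQ^d\,\langle a,b,c\rangle_d=\sum_{s\in\Sigma}\frac{a(s)\,b(s)\,c(s)}{\Delta(s)\prod_{i\notin J}y_i(s)}\,.
\]
\end{thm}

We extend $\chi_X$ linearly over the Novikov variables. The proof uses the following lemma.

\begin{lem}\label{gram}
We have $\chi_X(a\star b)=(\!(a,b)\!)\prod_{i\notin J}(1-Q_i)$. Up to a unit of $\bZ[P]$, the determinant of this bilinear form on $QK_T(X)$ is a product of powers of the $1-Q_i$.
\end{lem}

\begin{proof}
Let $\Gamma_d(X^w)$ be the union of the images of the genus zero stable maps of degree $d$ which meet $X^w$. By \cite[Section~3]{BCMP}, this is an opposite Schubert variety containing $X^w$, and
\[
(\!([\CO^w],b)\!)=\sum_dQ^d\,\chi_X\bigl([\CO_{\Gamma_d(X^w)}]\,b\bigr)\,.
\]
Taking $b=1$, we obtain $(\!(a,1)\!)=\chi_X(a)\prod_{i\notin J}(1-Q_i)^{-1}$ for all $a$. Since $(\!(a\star b,1)\!)=(\!(a,b)\!)$, the first assertion follows.

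The classical pairing $\chi_X(ab)$ is perfect, and the operator $[\CO^w]\mapsto\sum_dQ^d[\CO_{\Gamma_d(X^w)}]$ is triangular. So it suffices to show that its diagonal entry at $w$ is $\prod_{i\in I_w}(1-Q_i)^{-1}$, where
\[
I_w:=\{i\notin J\mid\Gamma_{\alpha_i^\vee}(X^w)=X^w\}\,.
\]
As $\Gamma_d(X^w)$ increases with $d$, the equality $\Gamma_d(X^w)=X^w$ implies that $d$ is supported on $I_w$. Conversely, for $i\notin J$ and $g\in G$, the curve $gP_{\{i\}}P_J/P_J$ has degree $\alpha_i^\vee$. Hence the preimage of $X^w$ in $G$ is stable under right multiplication by $P_{\{i\}}$ for $i\in I_w$, and therefore by $P_{J\cup I_w}$. Thus $X^w$ is a union of fibers of $X\to G/P_{J\cup I_w}$. This map contracts every connected curve whose degree $d$ is supported on $I_w$, so $\Gamma_d(X^w)=X^w$ for such $d$.
\end{proof}

\begin{proof}[Proof of Theorem~{\rm\ref{VI}}]
We identify $QK_G(X)$ with $S_J$. As an $R$-algebra, it is the finite free complete intersection defined by \eqref{bethe}, and the Jacobian determinant of these equations is $\pm\Delta$. By a theorem of Tate \cite[Appendix]{MR}, the $S_J$-module $\operatorname{Hom}_R(S_J,R)$ is free of rank one, with a generator $\tau$ such that $\Tr(f)=\tau(\Delta f)$ for all $f$; here $\Tr$ is the trace of $S_J$ over $R$. Hence there is $\omega\in S_J$ such that
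\begin{equation}\label{omega}
\chi_X(f)=\tau(\omega f)\,,\qquad\text{and so}\qquad\chi_X(\Delta f)=\Tr(\omega f)\qquad(f\in S_J)\,.
\end{equation}
We claim that $\omega=\prod_{i\notin J}x_i$.

The form $\tau(fg)$ is perfect, so the determinant of the form $\chi_X(fg)$ on $S_J$ is the norm of $\omega$, up to sign. The only $W$-invariant units of $\bZ[P]$ are $\pm1$. By Lemma~\ref{gram}, this norm is therefore a product of powers of the elements $1-Q_i=x_iy_i$, up to sign. As $\omega$ divides its norm in the polynomial ring $S_J$, it is a monomial in the $x_i,y_i$ with $i\notin J$, up to sign. Since $\tau(\omega)=\chi_X(1)=1$ and $\tau$ is $R$-linear, $\omega$ is not divisible by any $1-Q_i$. Thus $\omega=\pm m_\nu$, where $\nu_j=0$ for $j\in J$.

In order to find $\nu$ and the sign, we set $Q_i=0$ for $i\notin J$. Denote by $f^\circ$ the image of $f\in S_J$ in $K_G(X)=\bZ[P]^{W_J}$. For $i\notin J$, we have $y_i^\circ=\be^{-\varpi_i}$ and $x_i^\circ=\be^{\varpi_i}$, so $\omega^\circ=\pm\be^\nu$. On $K_G(X)$, the localization formula reads $\chi_X(f)=\Tr(f/\Lambda)$, where $\Lambda:=\prod_{\alpha\in\Phi^+\setminus\Phi_J^+}(1-\be^{-\alpha})$. The trace form is non-degenerate, so \eqref{omega} gives
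\[
\Delta^\circ=\pm\be^\nu\Lambda\,.
\]
On the other hand, applying the chain rule to $\ch_{\varpi_k}=H_{\varpi_k}(x^\circ,y^\circ)$, we obtain
\begin{equation}\label{chain}
\det(\vartheta_i\ch_{\varpi_k})_{i,k\in I}=\Delta^\circ\cdot\det(\vartheta_ix_j^\circ)_{i,j\in J}\,.
\end{equation}
By the Demazure character formula, $\pi_*[\CO(\mu)]\in\bZ[P]^{W_J}$ involves only weights of $V(\mu^+)$, and has highest term $\be^\mu$ if $\mu$ is dominant. So \eqref{xbundle} and Lemma~\ref{loops} show that $x_j^\circ$ has highest term $\be^{\varpi_j}$. Hence the last determinant in \eqref{chain} has highest term $\prod_{j\in J}\be^{\varpi_j}$. Comparing highest terms in \eqref{chain} by means of \eqref{jac}, we find that the sign is $+$, and that $\nu=\sum_{i\notin J}\varpi_i$. This proves the claim.

By Lemma~\ref{gram} and \eqref{omega}, we now have
\[
(\!(f,1)\!)=\frac{\Tr(\omega f/\Delta)}{\prod_{i\notin J}(1-Q_i)}=\Tr\Bigl(\frac{f}{\Delta\prod_{i\notin J}y_i}\Bigr)
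\]
for $f\in QK_G(X)$, and hence, by linearity, for $f\in QK_T(X)$. The trace is the sum over $\Sigma$. The theorem is the case $f=a\star b\star c$.
\end{proof}

\subsection{Difference equations for the $J$-function}

We conclude by returning to generic $q$ and to $X=G/B$. The algebra $\CH$ acts on power series in $Q$ with coefficients in $K_T(G/B)(\!(q^{-1})\!)$ by $q$-difference operators:
\begin{equation}\label{diffop}
\sL^\mu\longmapsto[\CO(\mu)]\prod_{i\in I}q^{-\mu_iQ_i\partial/\partial Q_i}\,,
\end{equation}
where $[\CO(\mu)]$ acts by the ordinary tensor product. Let $\mathbf{T}$ be the fundamental solution of small quantum $K$-theory defined in \cite[Section~2.4]{IMT}. It is linear over $\Bbbk[P][\![Q]\!]$, and $\mathcal{J}:=\mathbf{T}(1)$ is the small $K$-theoretic $J$-function of $G/B$. In \cite{K1}, Kato proves Theorem~\ref{kato}~(1) in the following form, which retains the loop rotation: under the identification $[w]=[\CO^w]$, the operator $\sL^{-\varpi_i}$ on $\CK$ is the shift operator
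\[
\mathbf{T}^{-1}\circ[\CO(-\varpi_i)]\,q^{Q_i\partial/\partial Q_i}\circ\mathbf{T}\,.
\]

\begin{cor}\label{Jfun}
Let $G$ be of arbitrary type, and let the commuting elements $\sH_\lambda$ given by \eqref{defH} act via \eqref{diffop}. Then
\[
\sH_\lambda\,\mathcal{J}=\ch_\lambda\cdot\,\mathcal{J}\qquad\text{for all }\lambda\in P^+\,.
\]
\end{cor}

\begin{proof}
By the result just quoted, $\mathbf{T}$ intertwines the action of $\CH$ on $\CK$ with the action \eqref{diffop}. It remains to apply $\mathbf{T}$ to the identity in Theorem~\ref{toda}.
\end{proof}

\end{document}
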